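\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}

\title{MMP for foliations with arbitrary singularities}
\author{Claude}
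\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 37F75}

\begin{document}

\begin{abstract}
We prove that every foliation on a complex projective variety is birational to a log canonical foliation on a $\Q$-factorial klt projective variety, and that on such a model the MMP with scaling exists and terminates. Thus every foliation, of any rank and in any dimension, has a minimal model or a Mori fibre space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cascini and Spicer \cite[Theorem 1.1]{CS} proved that a foliated pair of rank $r$ has a minimal model or a Mori fibre space under three hypotheses. Klt flips must terminate in dimension $r$, the foliation must be algebraically integrable, and the pair must be log canonical on a $\Q$-factorial klt variety. Building on \cite{CHLX}, Liu, Meng and Xie \cite{LMX} obtained contractions, flips and Mori fibre spaces without the first hypothesis. Minimal models of ordinary pairs have since been constructed in all dimensions \cite{OAI}.

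Much less is available without algebraic integrability. The MMP has been developed in dimension at most three \cite{McQ08,CS21,SS22,CS25}, in rank one \cite{McQ05}, and for smooth foliations of co-rank one \cite{CS26}. To apply it to a given foliation one first needs a model with log canonical singularities. For algebraically integrable foliations this comes from toroidal reduction \cite{AK}. For general foliations, to our knowledge, such a model was known to exist only in dimension at most three \cite{Sei,Cano,McP}.

\medskip

In this paper we remove all three hypotheses.

\begin{theorem}\label{t_main}
Let $\F$ be any foliation on a normal complex projective variety $X$. Let $\Delta$ be a $\Q$-divisor with coefficients in $[0,1]$ and with no $\F$-invariant component.
\begin{itemize}
\item[(a)] There is a birational morphism $\pi\colon Y\to X$ from a $\Q$-factorial klt projective variety such that $(\F_Y,\Delta_Y)$ is log canonical. Here $\F_Y=\pi^{-1}\F$, and $\Delta_Y$ is the sum of $\pi_*^{-1}\Delta$ and of the non-invariant exceptional prime divisors.
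\item[(b)] On any such $Y$, the $(K_{\F_Y}+\Delta_Y)$-MMP with scaling of an ample divisor can be run, and it terminates. Its output is a log canonical foliated pair $(\F',\Delta')$ on a $\Q$-factorial klt projective variety $Y'$ such that either
\begin{enumerate}
\item $K_{\F'}+\Delta'$ is nef; or
\item there is a contraction $Y'\to Z$ with $\dim Z<\dim Y'$ and $\rho(Y'/Z)=1$ such that $-(K_{\F'}+\Delta')$ is ample over $Z$.
\end{enumerate}
\end{itemize}
\end{theorem}

If $X$ is $\Q$-factorial klt and $(\F,\Delta)$ is log canonical, we may take $Y=X$. This gives the conclusion of \cite[Theorem 1.1]{CS} with no assumption on termination or on integrability. We do not claim that $Y$ is smooth, nor that every sequence of flips terminates. The only result quoted from a preprint is Theorem \ref{t_phase}. It is needed only for termination when $K_{\F_Y}+\Delta_Y$ is pseudo-effective.

\subsection{Sketch of the proof}
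We use the divisors $(1-t)K_X+tK_\F+B$, as \cite{C+24,C+25} do for algebraically integrable foliations. There are three steps.

In Section \ref{s_comparison} we show that, for $t<1$, the log discrepancies of such a divisor are comparable to those of an ordinary pair. The input is a Bochner estimate for the form which defines $\F$. Its proof uses a regularisation as in Guenancia \cite{Gue} and the special Fujita approximations of Trusiani \cite{Tru}.

In Section \ref{s_reduction} we increase $t$, and extract a divisor whenever the singularities stop being klt. This process ends by an ascending chain condition for the thresholds in $t$. That condition was conjectured by M\textsuperscript{c}Kernan, to whom, as far as we know, the idea of applying it to reduction of singularities is also due. Our proof of it adapts the method of \cite{MP}.

In Section \ref{s_mmp} we prove termination by an induction modelled on Shokurov's special termination \cite{Fuj07}. Away from finitely many log canonical centres, the Bott connection forces the steps to be steps of an ordinary MMP. To these we apply the argument of \cite{OAI}, in the form given by Hacon and Wang \cite{HW}.

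\section{Preliminaries}

\subsection{Notations and preliminary results}
Varieties are normal and quasi-projective over $\mathbb C$. Theorem \ref{t_main} is trivial for curves, so ambient varieties have dimension $n\ge2$. Divisors have real coefficients. We use \cite{KM,BCHM} freely. We say that $X$ is of {\bf Fano type} over $Z$ if $-(K_X+\Theta)$ is ample over $Z$ for some klt pair $(X,\Theta)$.

Let $E$ be a prime divisor over $X$. We write $D(E)$ and $\fa(E)$ for the orders along $E$ of an $\R$-Cartier divisor $D$ and of an ideal $\fa$. We write $A_X(E)$ and $A_{X,\Delta}(E)$ for log discrepancies. If $L$ is big, we set $\sigma(L)(E)=\inf\{G(E)\mid 0\le G\equiv L\}$. \emph{We regard all of these as functions on the set of divisors over $X$, and inequalities are meant in this sense.} They extend homogeneously to multiples of $\ord_E$.

Let $X$ be $\Q$-factorial and klt. Every divisor $D$ satisfies $|D|\le CA_X$ for some $C$. If $Y\to X$ is a resolution, then each of $A_X$ and $A_Y$ is bounded by a multiple of the other. By Bertini's theorem, for any $\delta>0$ an ample class has an effective member $H\le\delta A_X$; we call it a {\bf small} member. Similarly, given $\fa$ and $c\ge0$, there is a divisor $G$ with $c\fa\le G\le c\fa+\delta A_X$.

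On a smooth variety $Y$, the definition of multiplier ideals and their subadditivity \cite{Laz} give
\begin{equation}\label{e_mult}
G-A_Y\le\J(G)\le G,\qquad \sigma(L)-A_Y\le \J(\|L\|)\le\sigma(L)
\end{equation}
for $G$ effective and $L$ big. Apply this to a large multiple of $L$ on a resolution. It follows that a big divisor $L$ on a projective $\Q$-factorial klt variety $X$ is numerically equivalent to an effective divisor $G\le\sigma(L)+\delta A_X$.

\begin{theorem}[{\cite[Theorem 1.3]{CP}}]\label{t_CP}
Let $(Y,B)$ be a projective log smooth klt pair with $K_Y+B$ pseudo-effective. If $H^0(Y,\Omega^q_Y(N))\ne0$, then $K_Y+B+N$ is pseudo-effective.
\end{theorem}

Indeed, such a form gives a non-zero map from the $(n-q)$-th exterior power of the orbifold cotangent sheaf to $K_Y+B+N$. The next result is \cite[Theorem 1.1]{Xu20}, applied after localising at $x$.

\begin{theorem}\label{t_Xu}
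Let $\fb_\bullet$ be a graded sequence of ideals on a klt variety $X$, and let $x$ be a generic point of the cosupport of $\J(\fb_\bullet)$. Then some quasi-monomial valuation $v$ centred at $x$ satisfies $A_X(v)\le v(\fb_\bullet)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1]{OAI}, \cite[Theorem 4.1]{HW}}]\label{t_phase}
Let $(V_i,o_i)$ be Gorenstein klt germs of a fixed dimension at least two. Suppose that a finite cyclic group acts on $V_i$, fixes $o_i$, and admits a semi-invariant generator of the canonical sheaf. Let $g_i$ be an element of this group.

Then, after passing to a subsequence, there are an integer $l>0$ and divisorial valuations $v_i$ centred at $o_i$, with $A_{V_i}(v_i)$ bounded, such that $v_i(h)\equiv l\alpha \pmod{\mathbb Z}$ for every semi-invariant rational function $h\ne0$ on which $g_i$ acts by $e^{2\pi\sqrt{-1}\alpha}$.
\end{theorem}

\subsection{Foliations}
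Let $\omega\neq0$ be a rational $q$-form on $X$. For a divisor $E$ over $X$, let $\ell_E(\omega)$ be the order of $\omega$ as a section of $\Omega^q(\log E)$ at the generic point of $E$ (cf.\ \cite{Tem}). Define $\epsilon(E)\in\{0,1\}$ and a divisor $N=N_X$ on $X$ by
\[
\ell_E(\omega)=\ord_E\omega+1-\epsilon(E),\qquad N=-\sum_{E\subset X}(\ord_E\omega)E.
\]
A foliation $\F$ of co-rank $q$ is the kernel of a decomposable form $\omega$ such that $d\omega=\vartheta\wedge\omega$ for some rational $1$-form $\vartheta$. In this case $K_\F=K_X+N$, and $\epsilon(E)=0$ exactly when $E$ is invariant. We write $D=D^{\rm inv}+D^{\rm ninv}$ for the decomposition of a divisor according to $\epsilon$. Until Section \ref{s_mmp}, the form $\omega$ is arbitrary.

The following properties are checked in local coordinates.
\begin{itemize}
\item[(L1)] We have $\ell_E(\alpha\wedge\beta)\ge\ell_E(\alpha)+\ell_E(\beta)$, $\ell_E(\dlog f)\ge0$ and $\ell_E(d\alpha)\ge\ell_E(\alpha)$. If $\xi$ is a vector field tangent to $E$, then $\ell_E(\iota_\xi\alpha)\ge\ell_E(\alpha)$.
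\item[(L2)] If $\alpha$ comes from a subfield of $\mathbb C(X)$, then $\ell_E(\alpha)$ is its logarithmic order for the restriction of $\ord_E$ to that subfield.
\item[(L3)] On a log smooth model, let $f_I$ be the coefficients of $\omega$ in a basis of logarithmic forms. If $\ord_E$ is monomial, then $\ell_E(\omega)=\min_I\ord_Ef_I$. So on each cone of monomial valuations, $\ell(\omega)$ is a minimum of finitely many integral linear functions.
\end{itemize}
If $X$ is $\Q$-factorial, we put $w(E)=\ell_E(\omega)+N(E)$. There is a divisor $\Gamma\ge0$ such that
\begin{equation}\label{e_w}
-\Gamma\le w\le A_X+\Gamma .
\end{equation}
For the lower bound, expand $\omega$ in products of forms $\dlog f_i$. For the upper bound, wedge $\omega$ with such a product to get a non-zero $n$-form.

\subsection{Foliated pairs}
Fix a rational $n$-form $\eta$ with divisor $K_X$. For $t\in[0,1]$, a {\bf $t$-pair} $(X,\omega,B)$ is given by a divisor $B\ge0$ such that $L=K_X+tN+B$ is $\R$-Cartier. Its {\bf log discrepancy} is
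\[
a(E)=\ell_E(\eta)-t\,\ell_E(\omega)-L(E).
\]
If $X$ is $\Q$-factorial, then $a=A_X-B-tw$. For a foliation and $t=1$, the number $a(E)$ is the discrepancy of $(\F,B)$ plus $\epsilon(E)$. So $(\F,B)$ is log canonical if and only if $a\ge0$.

If $b\ge 0$ is any function, an {\bf lc place} of $b$ is a divisor $E$ with $b(E)=0$, and its centre is an {\bf lc centre}.

\begin{lemma}\label{l_adj}
Let $z$ be a regular function on $W$ whose divisor $W_0$ is prime and normal. Let $(W,\omega,B)$ be a $t$-pair with $dz\wedge\omega=0$ and $a(W_0)=0$.

Then $L|_{W_0}$ is the divisor of a $t$-pair $(W_0,\omega_0,B_0)$. The coefficients of $B_0$ are non-negative integral combinations of $t$ and of the coefficients of $B$. Moreover, write a divisor $\Gamma$ over $W_0$ as a component of $W_0'\cap\Gamma'$ on a log resolution of $W$, and let $E_m$ be its blow-up with weights $(m,1)$. Then $a_0(\Gamma)=a(E_m)$ for $m\gg0$.
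\end{lemma}

\begin{proof}
Rescale $\eta$ and $\omega$ to have logarithmic order zero along $W_0$, and let $\eta_0$ and $\omega_0$ be their residues. At the generic point of $\Gamma$, the form $\dlog z$ is part of a logarithmic basis, and it divides $\omega$. So the coefficients of $\omega_0$ are the restrictions of those of $\omega$. By (L3), $\ell_{E_m}(\omega)=\ell_\Gamma(\omega_0)$ for $m\gg0$. The same holds for $\eta$ and for $L$, which proves the formula.

At a codimension one point of $W_0$, the variety $W$ is smooth. Locally we may assume that $\omega=dz\wedge\omega'$ with $\omega'$ regular and $N=0$. Then $B_0=(B-(1-t)W_0)|_{W_0}+t\operatorname{div}(\omega'|_{W_0})$.
\end{proof}

\section{Comparison with ordinary pairs}\label{s_comparison}

A big divisor $L$ is {\bf stable} if $\mathbb B_+(L)=\mathbb B_-(L)$. Stable classes form an open dense set \cite{ELMNP}. The next lemma is a version of \cite[Theorem B]{Tru}, and we include a proof.

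\begin{lemma}\label{l_fujita}
Let $L$ be a stable big $\Q$-divisor on a smooth projective variety $Y$, and let $S$ be a simple normal crossing divisor. Then there are an ample divisor $H_0$ and, for sufficiently divisible $k$, log resolutions $\pi\colon Y_k\to Y$ of $S$ with decompositions
\[
\pi^*(L+2H_0/k)=P_k+Z_k
\]
such that $P_k$ is ample, $Z_k\ge0$, and $Z_k+\pi^*S+\Exc\pi$ has simple normal crossing support. As $k\to\infty$, we have $Z_k(E)\to\sigma(L)(E)$ for each $E\subset Y$, and
\[
(Z_k+K_{Y_k/Y})\cdot P_k^{n-1}\longrightarrow0.
\]
\end{lemma}

\begin{proof}
Let $\J_k=\J(\|kL\|)$. The cosupports of these ideals increase, and their union is $\mathbb B_-(L)$ \cite{ELMNP}. So there is $k_0$ such that the cosupport is $\mathbb B_+(L)$ for all $k$ divisible by $k_0$. By Nadel vanishing, there is an ample $H_0$ such that $\J_{k_0}(H_0)$ and all the sheaves $\J_k(kL+H_0)$ are globally generated.

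Let $\pi$ be a log resolution of $\J_k$ and $S$ which is an isomorphism outside $\mathbb B_+(L)$, and let $kZ_k$ be the divisor of $\J_k$. Then $kP_k$ is free. By \eqref{e_mult}, $\sigma(L)-A_Y/k\le Z_k\le\sigma(L)$. Hence $P_k^n\ge\vol(L)$, and the orthogonality estimate \cite[Theorem 11.4.21]{Laz} gives $Z_k\cdot P_k^{n-1}\to0$.

Let $F\subset Y_k$ be an exceptional divisor with $F\cdot P_k^{n-1}>0$. General sections $s_0,\dots,s_{n-1}$ of $\J_k(kL+2H_0)$ have order $kZ_k(F)$ along $F$, and the ratios $s_i/s_0$ are algebraically independent on $F$. Let $s_n$ be the product of general sections of $\J_k(kL+H_0)$ and of $\J_{k_0}(H_0)$. Since $\J_{k_0}(F)>0$, the form $\bigwedge_{i=1}^n\dlog(s_i/s_0)$ has logarithmic order zero along $F$. Its product with $s_0\cdots s_n$ is a regular section of $K_Y+(n+1)(kL+2H_0)$, whose order along $F$ is
\[
(n+1)kZ_k(F)+\J_{k_0}(F)-A_Y(F).
\]
Fix $c>0$ such that the stable base locus of $M=(n+1)(cL-2H_0)-K_Y$ lies in $\mathbb B_+(L)$. The order above is at least $(n+1)(k+c)\sigma(L)(F)-\sigma(M)(F)$. Therefore
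\[
A_Y(F)\le\J_{k_0}(F)+\sigma(M)(F)\le C\J_{k_0}(F)\le Ck_0Z_k(F),
\]
where $C$ does not depend on $k$ or $F$, and the last inequality is subadditivity. Thus $K_{Y_k/Y}\cdot P_k^{n-1}\to0$. Finally, we make $P_k$ ample by adding to $Z_k$ a sufficiently small exceptional divisor.
\end{proof}

\begin{theorem}\label{t_bochner}
Let $(Y,B)$ be a projective klt pair with $Y$ smooth and $K_Y+B\equiv G\ge0$. Let $E\subset Y$ be a prime divisor such that $B+G+E$ has simple normal crossing support, and let $H$ be ample.

Then $L=G+N+H$ is big and $\sigma(L)(E)\le G(E)+w(E)$.
\end{theorem}

\begin{proof}
The case $q=0$ is clear, so let $q\ge1$. By Theorem \ref{t_CP}, $L$ is big. After perturbing $H$, we may assume that $L$ is a stable rational class.

\medskip

\emph{Step 1: the metrics.}
We view $\omega$ as a holomorphic section of $\Omega_Y^q(N)$. Fix smooth metrics on $G$ and $N$ with curvatures $\Theta_G$ and $\Theta_N$, so that $dd^c\log|G|^2=[G]-\Theta_G$. Let $\mu$ be a singular volume form with $\Ric\mu=[B]-[G]$.

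Let $h$ be a K\"ahler form in the class of $H$, and fix a small $\beta>0$. Let $\chi$ be a small multiple of $\sum|s_i|^{2\beta}$, where the $s_i$ define the components of $B+E$. Then $g=h+dd^c\chi\ge h/2$ has cone angle $2\pi\beta$ along these components. In particular $\mu\le Cg^n$.

Take $Y_k$, $P_k$ and $Z_k$ from Lemma \ref{l_fujita}. With $h_0$ a K\"ahler form in the class of $H_0$, put $\alpha_k=\Theta_G+\Theta_N+h+2h_0/k$. Fix $\kappa\in(0,1)$ such that $\kappa\alpha_k\ge-h/4$ for all $k$. We omit $\pi^*$ from the notation. On $Y_k$ we have $\Ric\mu=[B_k]-[G+R_k]$, where $(Y_k,B_k)$ is klt and $0\le R_k\le K_{Y_k/Y}$.

Let $D=\sum d_i\{s_i=0\}\ge0$ be supported on $D_k=G+R_k+Z_k+B_k$. For $\delta>0$ put
\[
\lambda_\delta(D)=\sum d_i\log(1+\delta|s_i|^{-2}),\qquad [D]_\delta=[D]+dd^c\lambda_\delta(D).
\]
The form $[D]_\delta$ is smooth. For the finitely many $D$ used below,
\[
[D]_\delta\ge-b_\delta,\qquad b_\delta=\sum_i\frac{\delta}{|s_i|^2+\delta}\,h_k,
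\]
where $h_k$ is a K\"ahler form on $Y_k$ which does not depend on $\delta$.

By the Aubin--Yau theorem \cite{Yau}, there are a K\"ahler form $\theta$ in the class of $P_k$ and a function $\psi$ such that
\begin{gather*}
\theta+[Z_k]=\alpha_k+dd^c\psi,\\
\theta^n=\exp\big(\kappa\psi+\lambda_\delta(G+R_k+\kappa Z_k)-\lambda_\delta(B_k)\big)\,\mu .
\end{gather*}

Fix $k$ and let $\delta\to0$. As $\int\theta^n$ is constant, the smooth potentials $\psi-\log|Z_k|^2$ are bounded above, by $L^1$-compactness of normalised quasi-psh functions. So the densities of $\theta^n$ are bounded by a fixed $L^p$ function with $p>1$, and the potentials have bounded oscillation \cite{Kolo}. The Chern--Levine--Nirenberg inequality then bounds $\int|\log|s_i||\,h_k\wedge\theta^{n-1}$. It follows that $\int b_\delta\wedge\theta^{n-1}\to0$.

Put $\Upsilon=[R_k+(1+\kappa)Z_k]_\delta+b_\delta\ge0$ and $U=\{\lambda_\delta(D_k)\le1\}$. By Lemma \ref{l_fujita}, we can choose $\delta=\delta(k)$ so that, as $k\to\infty$,
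\begin{equation}\label{e_small}
\int\Upsilon\wedge\theta^{n-1}\to0,\qquad \int_{Y_k\setminus U}(\theta^n+\mu)\to0 .
\end{equation}
From now on, constants are independent of $k$. The integrals $\int_Ue^{\kappa\psi}\mu$ are bounded above and away from zero, and $\psi$ is $\alpha_k$-psh on $Y$. So $\psi$ stays bounded in $L^1(Y)$.

\medskip

\emph{Step 2: the Bochner inequality.}
We have
\[
\Ric\theta=-\kappa\theta+\kappa\alpha_k-[G+R_k+\kappa Z_k]_\delta+[B_k]_\delta\ge-\kappa\theta-\Xi,
\]
where $\Xi=h/4+[G+R_k+\kappa Z_k]_\delta+b_\delta\ge0$. So the sum of any $q$ eigenvalues of $\Ric\theta$ is at least $-n-\tr_\theta\Xi$. Away from the zeros of $\omega$, the Bochner formula gives
\[
\tr_\theta dd^c\log|\omega|^2_\theta\ge-n-\tr_\theta(\Xi+\Theta_N).
\]
Hence the function
\[
f=\log|\omega|_\theta^2+\log|G|^2+\lambda_\delta(G)-\psi-\lambda_\delta(Z_k)+\chi/2
\]
satisfies
\[
\tr_\theta dd^cf\ge\tfrac12\tr_\theta g-2n-\tr_\theta\Upsilon .
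\]
The function $e^f$ is continuous on $Y_k$. Integrating Kato's inequality for $\max\{f,c\}$, we get for every $c$
\begin{equation}\label{e_kato}
\int_{f>c}\big(\tfrac12\tr_\theta g-2n\big)\theta^n\le n\int\Upsilon\wedge\theta^{n-1}.
\end{equation}

On $U$ we have $\theta^n\le Ce^{\kappa\psi}g^n$, so $e^{-\kappa\psi/n}\le C\tr_\theta g$. Also $|\omega|_\theta^2\le C(\tr_\theta g)^q$. Thus $f\le C+(q+n/\kappa)\log\tr_\theta g$ on $U$. So we can fix $c$ such that $\tr_\theta g\ge4n+2$ on $U\cap\{f>c\}$. By \eqref{e_small} and \eqref{e_kato}, the $\theta^n$-measure of $U\cap\{f>c\}$ tends to zero. As $\psi$ is bounded in $L^1$, its $\mu$-measure tends to zero as well.

\medskip

\emph{Step 3: conclusion.}
The function $\psi-Z_k(E)\log|s_E|^2$ is uniformly quasi-psh and bounded in $L^1$, hence bounded above. Moreover $|\omega|_g^2\le(\tr_g\theta)^q|\omega|^2_\theta$. So on $U\cap\{f\le c\}$ we have
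\[
\big(|\omega|_g^2\,|G|^2\,|s_E|^{-2Z_k(E)}\big)^{1/q}\le C\tr_g\theta .
\]
The integrals $\int(\tr_g\theta) g^n\le nP_k\cdot H^{n-1}$ are bounded. By Fatou's lemma,
\[
\int_Y\big(|\omega|_g^2\,|G|^2\,|s_E|^{-2\sigma(L)(E)}\big)^{1/q}g^n<\infty.
\]
Near a general point of $E$ we have $|\omega|_g\ge C^{-1}|s_E|^{w(E)}$, and the density of $g^n$ is comparable to $|s_E|^{2\beta-2}$. Therefore $w(E)+G(E)-\sigma(L)(E)>-q\beta$. Now let $\beta\to0$.
\end{proof}

In the rest of this section, $X$ is $\Q$-factorial and klt, $X\to Z$ is a projective morphism, and $H$ is ample over $Z$.

\begin{proposition}\label{p_two}
Let $\Delta,G\ge0$ satisfy $K_X+\Delta\equiv_ZG$ and $A:=A_X-\Delta+G>0$. Then for every $\delta>0$ there is an effective $T\equiv_ZG+N+H$ such that
\[
w-A-\delta A_X\le T-G\le w+\delta A_X .
\]
\end{proposition}

\begin{proof}
First let $X$ be smooth and let $Z$ be a point. Take a divisor $E_0$ over $X$ and a log resolution $\pi\colon Y\to X$ of $\Delta+G$ and $E_0$. Write the crepant pull-back of $\Delta-G$ as $B_Y-G_Y$, with $B_Y,G_Y\ge0$ having no common component. Then $(Y,B_Y)$ is klt, $K_Y+B_Y\equiv G_Y$ and $\pi_*G_Y\le G$.

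Choose an arbitrarily small exceptional $F\ge0$ with $\pi^*H-F$ ample. By Theorem \ref{t_bochner}, there is an effective $T_Y\equiv G_Y+N_Y+\pi^*H-F$ such that $(T_Y-G_Y-N_Y)(E_0)$ exceeds $\ell_{E_0}(\omega)$ by as little as we like. The divisor
\[
T_1=T_Y-G_Y-N_Y+F+\pi^*(G+N)
\]
is numerically trivial over $X$ and has effective push-forward. So it is the pull-back of an effective divisor $T_1\equiv G+N+H$. We have $T_1(E_0)\le(G+w)(E_0)$ up to an arbitrarily small error. On every exceptional divisor of $\pi$ we have $T_1\ge G+w-A-1$.

Let $p\gg0$. By Nadel vanishing, there is a Cartier divisor $M$, at bounded numerical distance from $p(G+N+H)$, such that $\J(pT_1)(M)$ is globally generated for all $T_1$ as above. Let $V\subset H^0(X,M)$ be the space of sections which vanish to order at least $p(G+w-A-1)-A_X$ along every exceptional divisor over $X$. Finitely many of these conditions define $V$, and we choose $Y$ to contain the corresponding divisors. By \eqref{e_mult}, $V$ contains the sections of $\J(pT_1)(M)$. Since $E_0$ was arbitrary, the base ideal of $V$ has order at most $p(G+w)$ along every divisor.

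Let $pT$ be a general member of $V$. Then $T\le G+w+A_X/p$. The function $\phi=T-G-w+A+A_X/p$ is at least $-1$ on exceptional divisors. Given any $E$, blow up a general divisor of $E$ with weights $(m,1)$ to get $E_m$. By (L3), $\phi(E_m)/m\to\phi(E)$. Hence $\phi\ge0$. To obtain exactly the required class, we start with $H/2$ in place of $H$ and add a small ample divisor to $T$.

We now treat the general case. After adding small ample divisors to $\Delta$ and $G$, and decreasing $H$, we may assume that $K_X+\Delta\sim_\R G$. Compactify $Z$ so that the boundary is the support of an effective Cartier divisor $P$. Let $Y\to\overline Z$ be a log smooth compactification of a resolution $\pi$ of $X$. Write $K_Y+\Delta_Y\sim_\R G_Y$, with $\Delta_Y,G_Y\ge0$ pushing forward to $\Delta,G$ on $X$. Add a large multiple of $P$ to $G_Y$, and restore the equivalence by adding small ample divisors from $\overline Z$ to both sides. Then $A_Y-\Delta_Y+G_Y>0$ on all of $Y$.

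Apply the first case with a sufficiently small ample divisor $H_Y$. The divisor $T_Y-G_Y-N_Y-H_Y$ is numerically trivial, so over $X$ it is the pull-back of its push-forward. Thus we may take for $T$ the sum of $\pi_*T_Y$ and of a small member of $H-\pi_*H_Y$.
\end{proof}

\begin{theorem}\label{t_comp}
Let $(X,\omega,B)$ be a $t$-pair with $t<1$. Let $G\ge0$ satisfy $K_X+tN+B\equiv_ZG$ and $b:=a+G\ge0$.

Then for every $\delta>0$ there is $\Delta\ge B$ with $K_X+\Delta\equiv_Z\frac{G}{1-t}+H$ and
\[
b-\delta A_X\le A_{X,\Delta}+\frac G{1-t}\le\frac b{1-t}+\delta A_X .
\]
\end{theorem}

\begin{proof}
We may assume that $H\ge0$. Choose small $\Delta_0,G_0\ge0$ with $K_X+\Delta_0\equiv_ZG_0$, and fix a small $\gamma>0$. We construct $\Delta_k,G_k\ge0$ such that $K_X+\Delta_k\equiv_ZG_k$ and $A_k:=A_X-\Delta_k+G_k>0$. Note that $A_0\ge A_X/2$.

Proposition \ref{p_two} gives an effective $T_k\equiv_ZG_k+N+\gamma H$ with
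\[
-\tfrac\gamma4A_X\le w-T_k+G_k\le A_k+\tfrac\gamma4A_X .
\]
Put
\begin{align*}
\Delta_{k+1}&=(1-\gamma)(B+tT_k)+\gamma\Delta_0,\\
G_{k+1}&=(1-\gamma)(G+tG_k+t\gamma H)+\gamma G_0.
\end{align*}
Then $A_{k+1}=(1-\gamma)\big(b+t(w-T_k+G_k)+t\gamma H\big)+\gamma A_0$. Hence
\[
(1-\gamma)b+\tfrac\gamma4A_X\le A_{k+1}\le b+tA_k+C\gamma A_X,
\]
with $C$ independent of $k$ and $\gamma$. For $k\gg0$ we get $A_k\le b/(1-t)+O(\gamma)A_X$. Moreover $G_k-G/(1-t)$ is then a combination of $G$, $G_0$ and $H$ with coefficients $O(\gamma)$. We take for $\Delta$ the sum of $\Delta_k+\gamma B$ and of a small member of the relatively ample class $H+G/(1-t)-G_k-\gamma B$.
\end{proof}

\begin{corollary}\label{c_local}
Let $(X,\omega,B)$ be a $t$-pair with $t<1$. Let $\fa$ be a non-zero ideal, let $c\ge0$, and put $b=a-c\fa$.
\begin{enumerate}
\item Suppose that $b\ge0$. Any finite set of exceptional lc places is the set of exceptional divisors of a projective birational morphism $\pi\colon Y\to X$ with $Y$ $\Q$-factorial. Every such $Y$ is of Fano type over $X$, and
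\[
b\le A_{Y,\pi_*^{-1}\Theta+\Exc\pi}
\]
whenever $0\le\Theta(E)\le\max\{B(E),1-\frac{b(E)}{1-t}\}$ for all prime divisors $E\subset X$. The case $Y=X$ is allowed.
\item Suppose that $b\ge0$. Then there are finitely many lc centres outside of which $b\ge\gamma A_X$ for some $\gamma>0$.
\item Suppose that a torus acts on $X$, preserving $B$, $\fa$ and the line $\mathbb C\omega$. If $b\ge0$ on all torus invariant divisors over $X$, then $b\ge0$, and all lc places are torus invariant.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $b\ge0$, and choose a divisor $G$ with $c\fa\le G\le c\fa+\gamma A_X$. Then $(1-\gamma)(a-G)+\gamma A_X\ge0$ is the log discrepancy of a $(1-\gamma)t$-pair. Apply Theorem \ref{t_comp} to this pair over $Z=X$, where its divisor is numerically trivial, and slightly decrease the resulting boundary. For every $\delta>0$ we get a klt pair $(X,\Delta)$ with
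\begin{equation}\label{e_local}
\Delta\ge(1-\delta)B,\qquad b-\delta A_X\le A_{X,\Delta}\le\frac b{1-t}+\delta A_X .
\end{equation}

(1) The given divisors have $A_{X,\Delta}<1$ for small $\delta$. So $Y$ exists by \cite[Corollary 1.4.3]{BCHM}, and it is of Fano type over $X$. The crepant boundary on $Y$ is at least $(1-O(\delta))(\pi_*^{-1}\Theta+\Exc\pi)$. Now let $\delta\to0$.

(2) Put $K=2/(1-t)$. By \eqref{e_w}, there is a divisor $\Gamma\ge0$ with $b\ge(1-t)(A_X-\Gamma/2)$. So $A_X\le\Gamma$ wherever $A_X>Kb$, and \eqref{e_local} gives $\Delta+\delta\Gamma\ge A_X-Kb$. Let $\fb_k$ be the sum of the ideals $\OO_X(-k\Delta')$, over all effective $\Delta'\ge A_X-Kb$ with $k\Delta'$ Cartier. This is a graded sequence. Letting $\delta\to0$, we find
\[
b\le A_X-\fb_\bullet\le Kb .
\]
Thus $b\ge\gamma A_X$ outside the cosupport of $\J(\fb_\bullet)$.

Let $x$ be a generic point of this cosupport, and take $v$ as in Theorem \ref{t_Xu}. It lies in the interior of a cone of monomial valuations. There $\fb_\bullet$ is concave, hence continuous, so $b(v)=0$. By (L3), $b$ is linear on the cones of a rational subdivision. As $b\ge0$, it vanishes at rational points near $v$. These give lc places centred at $x$.

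(3) If $b\ge0$, then by \eqref{e_local} the lc places with $A_X\le C$ have $A_{X,\Delta}<1$ for small $\delta$. So they are finite in number, and therefore torus invariant. If $b\not\ge0$, let $s\in(0,1)$ be maximal with $(1-s)A_X+sb\ge0$. By (2), this function has an lc place. That place is torus invariant and has $b<0$, a contradiction.
\end{proof}

Applying (1) with $B=0$ and small $t>0$, we see in particular that $w\ge0$.

\section{Reduction of singularities}\label{s_reduction}

\begin{theorem}\label{t_acc}
Fix $n$, a number $\tau\in(0,1]$, and a set $\Phi\subset[0,\infty)$ satisfying the DCC. Then there is $\gamma>0$ with the following property.

Let $(X,\omega,B)$ be a $\tau$-pair such that $X$ is $\Q$-factorial klt of dimension $n$ and $B$ has coefficients in $\Phi$. If $(1-s)A_X+sa\ge0$ for some $s\in(1-\gamma,1)$, then $a\ge0$.
\end{theorem}

\begin{proof}
We may assume that $\Phi$ contains $0$, $\tau$ and $1-\tau$, and is closed under addition. Restricting a form to a divisor loses information, so we pass to the normal bundle instead. This leads us to allow torus actions.

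A {\bf Seifert bundle} over $X$ is a variety
\[
\widetilde X=\Spec_X\bigoplus_{u\in\mathbb Z^p}\OO_X\big(\lfloor\textstyle\sum u_iM_i\rfloor\big)x^u,
\]
where the $M_i$ are $\Q$-Cartier $\Q$-divisors. Equivalently, $\widetilde X$ is normal and affine over $X$, and $\Gm^p$ acts faithfully with finite stabilisers and quotient $X$ (cf.\ \cite[\S9.3]{Kol13}). The divisor $K_{\widetilde X}$ is the pull-back of $K_X+\Theta$, where the coefficients of $\Theta$ have the form $1-1/e$. Torus invariant divisorial valuations on $\widetilde X$ correspond by restriction to divisorial valuations on $X$, and $A_{\widetilde X}$ corresponds to $A_{X,\Theta}$.

A {\bf datum} on $X$ is a $\tau$-pair $(\widetilde X,\omega,B)$ on an $n$-dimensional Seifert bundle. We require that $X$ is $\Q$-factorial, that $(X,\Theta)$ is klt, that $\omega$ and $B$ are torus invariant, and that $B$ has coefficients in $\Phi$. Then $\widetilde X$ is $\Q$-factorial and klt. We regard $L$ as a divisor on $X$, and $a$ as a function on divisors over $X$. By Corollary \ref{c_local}(3), this does not change the meaning of log canonicity. Put
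\[
L_s=(1-s)(K_X+\Theta)+sL,\qquad a_s=(1-s)A_{X,\Theta}+sa .
\]
Data push forward under the steps of an MMP which keeps $(X,\Theta)$ klt. We prove the following two statements for data with $\dim X\le c$ and for $s<1$ close enough to $1$.
\begin{itemize}
\item[$(A_c)$] If $a_s\ge0$, then $a\ge0$.
\item[$(B_c)$] If $a_s\ge0$, there is no contraction $X\to Z$ with $\dim Z<\dim X$ such that $L_s\equiv_Z0$ and $-(K_X+\Theta)$ is nef and big over $Z$.
\end{itemize}
Statement $(B_0)$ is vacuous, and $(A_n)$ contains the theorem.

\medskip

\emph{$(B_{c-1})$ implies $(A_c)$.}
Suppose that $a\not\ge0$, and take $s$ maximal with $a_s\ge0$. By Corollary \ref{c_local}, $a_s$ has an lc place $E$, and it is torus invariant. If it were a divisor on $X$, we would have $1/s\in\Phi$, which is impossible for $s$ near $1$. So $E$ is exceptional.

The extraction of $E$ over $\widetilde X$ is unique, hence equivariant. Its quotient $Y\to X$ satisfies $0\le a_s\le A_{Y,\Theta+E}$ by Corollary \ref{c_local}(1), and $-(K_Y+\Theta+E)$ is ample over $X$. By tie-breaking (cf.\ \cite[Lemma 1]{Xu14}), we may shrink $X$ and replace $E$ by another lc place of $(Y,\Theta+E)$ so that $(Y,\Theta+E)$ becomes plt.

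Let $W\to Y$ be the Seifert bundle given by the strict transforms of the $M_i$ and by $M_{p+1}=E$. The preimage $W_0$ of $E$ is the divisor of $z=x_{p+1}$. The pair $(W,W_0)$ is plt. So $W_0$ is a klt Seifert bundle over $E$, and $K_E+\Theta_E=(K_Y+\Theta+E)|_E$.

Consider the $\tau$-pair on $W$ with form $\omega\wedge\dlog z$, whose boundary is the transform of $B$ plus $(1-\tau)W_0$. Its divisor $L_s$ has the same coefficients as before away from $E$. Since $a_s(E)=0$, the convex combination $(1-s)(K_W+W_0)+sL$ is the pull-back of $L_s$ from $X$, and its log discrepancy is $a_s$.

Lemma \ref{l_adj} now gives a datum on a small $\Q$-factorialisation of $E$ with $a_s\ge0$. Over the image of $E$ in $X$, its divisor $L_s$ is trivial and $-(K_E+\Theta_E)$ is nef and big. This contradicts $(B_{c-1})$.

\medskip

\emph{$(A_c)$ implies $(B_c)$.}
Take a sequence of counterexamples with $s\to1$. We pass to subsequences and shrink $Z$ freely. After a $(K_X+\Theta)$-MMP, we may assume that $X\to Z$ is a Mori fibre space. Then $L\equiv_Z-\frac{1-s}s(K_X+\Theta)$ is ample over $Z$.

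Say that the sequence has \emph{type $m$} if each member has a klt boundary $\Delta\ge\Theta$ with $K_X+\Delta\equiv_Z0$, such that $m$ horizontal components of $\Delta$ have coefficient at least $1/2$ and satisfy $a=0$. If $d$ is the relative dimension, then $m\le2(d+1)$, by \cite[18.22]{K+} applied to the cone over a general fibre $F$. Choose a sequence with $d$ minimal, and then with $m$ maximal.

Suppose first that the fibres $F$ are $\varepsilon$-lc for a fixed $\varepsilon>0$. By \cite[Theorem 1.1]{Bir}, they carry very ample divisors $H$ such that $H$ and $K_F$ have bounded degree. Then $\lceil\Theta\rceil|_F$ has bounded degree. The degrees of $L|_F$ are positive and tend to zero.

Let $N'$ be the integral divisor on $X$ which has coefficient $-\ell_E(\omega)$ along each component $E$ of $\Theta$, and agrees with $N$ elsewhere. Then $L=K_X+\tau N'+B'$. The coefficients of $B'$ lie in $\Phi$ or have the form $1-(1-\phi)/e$ with $\phi\in\Phi$, and $\phi\le1$ by $(A_c)$. So they lie in a DCC set. Write $\omega=\sum\alpha_I\wedge\dlog x_I$, and choose $I$ maximal with $\alpha_I\ne0$. Then $\alpha_I$ is a form on $X$ with poles bounded by $N'+\lceil\Theta\rceil$. Wedging it with forms from $Z$ and with the Wronskian form of suitable sections of $H$, we see that $K_F+(N'+\lceil\Theta\rceil)|_F+(d+1)H$ is linearly equivalent to an effective divisor. So the integers $\deg N'|_F$ are bounded below. Hence the degrees of $L|_F$ lie in a DCC set, a contradiction.

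We may therefore assume that there are horizontal exceptional divisors $E$ with $\varepsilon:=A_X(E)\to0$. Let $\pi\colon Y\to X$ extract $E$. Then $Y$ is of Fano type over $Z$. Define a datum on $Y$ by taking strict transforms, and by choosing the coefficient of $B$ along $E$ so that the new log discrepancy of $E$ is zero. Its divisor is $\pi^*L+a(E)E$, which is big over $Z$ by $(A_c)$. Run a $(-L)$-MMP over $Z$. It ends with a Mori fibre space $X'\to Z'$ on which $L$ is relatively ample.

Put $s'=(1-\varepsilon)s$ and $\Lambda=\pi^*\big((1-\varepsilon)L_s+\varepsilon(K_X+\Delta)\big)\equiv_Z0$. The log discrepancy of $\Lambda$ is $(1-\varepsilon)a_s+\varepsilon A_{X,\Delta}\ge0$. By Corollary \ref{c_local}(1), its value at $E$ is at most $\varepsilon\le1-s'$. It follows that $\Lambda\ge L_{s'}$ on $Y$, and so on every model of the MMP.

Thus $a_{s'}\ge0$ on every model, and $a\ge0$ on every model by $(A_c)$. An $L$-positive contraction of a divisor with $a=0$ would give it negative log discrepancy. So neither $E$ nor any of the $m$ given divisors is contracted. On $X'$ we have $L_{s''}\equiv_{Z'}0$ for some $s''\in[s',1)$, and we get a new sequence of counterexamples. As $d$ is minimal, $Z'\to Z$ is birational. The crepant transform of $\Delta$ then shows that the new sequence has type $m+1$, a contradiction.
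\end{proof}

\begin{theorem}\label{t_res}
Let $(Y_0,D_0)$ be log smooth with $D_0$ reduced, and let $\omega\ne0$ be a rational form.

Then there is a projective birational morphism $\pi\colon Y\to Y_0$, with $Y$ $\Q$-factorial and klt, such that for $D=\pi_*^{-1}D_0+\Exc\pi$ both the pair $(Y,D)$ and the $1$-pair $(Y,\omega,D^{\rm ninv})$ are log canonical.
\end{theorem}

\begin{proof}
By the ACC for log canonical thresholds \cite[Theorem 1.1]{HMX}, there is $c<1$, depending only on $n$, such that $(Y,D)$ is log canonical whenever $Y$ is $\Q$-factorial, $D$ is reduced and $(Y,cD)$ is klt.

Consider a $\Q$-factorial model $Y\to Y_0$ with $(Y,cD)$ klt, for instance $Y_0$ itself. Let $a_1$ be the log discrepancy of $(Y,\omega,D^{\rm ninv})$. Then
\[
a_t=(1-t)A_{Y,cD}+ta_1
\]
is the log discrepancy of the $t$-pair with boundary $(1-t)cD+tD^{\rm ninv}$. Let $t=t(Y)\in(0,1]$ be maximal with $a_t\ge0$. If $t=1$ we are done, so suppose that $t<1$.

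By Corollary \ref{c_local}(2), the union $V$ of the lc centres of $a_t$ is non-empty, and is the union of the centres of finitely many lc places $E_i$. These are exceptional, since $a_t>0$ on the divisors of $Y$. Let $Y'\to Y$ extract them. As $Y$ is $\Q$-factorial, the preimage of $V$ is $\bigcup E_i$. The corresponding function on $Y'$ is
\[
a'_t=a_t+(1-t)(1-c)\sum E_i>0 .
\]
By Corollary \ref{c_local}(1), $a'_t\le A_{Y',cD'}$, so $(Y',cD')$ is klt. By Corollary \ref{c_local}(2) and \eqref{e_w}, we have $t(Y')>t(Y)$.

If this process never reached $t=1$, we would get models $Y_j$ whose thresholds $t_j$ strictly increase to some $\tau\le1$. On $Y_j$, with $s=t_j/\tau$, we have $(1-s)A_{Y_j}+sa_\tau\ge a_{t_j}\ge0$. By Theorem \ref{t_acc}, $a_\tau\ge0$ for $j\gg0$. This contradicts $t_j<\tau$.
\end{proof}

These models can be used in the same way as log resolutions.

\begin{corollary}\label{c_res}
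Let $(W,\omega,B)$ be a $t$-pair, and let $b=a-c\fa$.
\begin{enumerate}
\item There is a $\Q$-factorial model $Y\to W$, with finitely many prime divisors $E_i$, such that $\fa=\sum\fa(E_i)E_i$ and $b\ge\sum b(E_i)E_i$. It depends only on $\omega$, $\fa$ and $\Supp B$, and the $E_i$ may be chosen to include any given divisor.
\item Suppose that $a\ge0$, and let $\Sigma\subsetneq W$ be closed. Then the lc centres contained in $\Sigma$ have finitely many maximal elements. Outside of these, $a\ge\gamma I_\Sigma$ for some $\gamma>0$.
\item In the setting of Lemma \ref{l_adj}, suppose that $t<1$, that $(W,W_0)$ is $\Q$-factorial and plt, and that $\fa|_{W_0}\ne0$. If $a_0-c\fa|_{W_0}\ge0$, then $b\ge0$ near $W_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{t_res} to a log resolution of $B$ and $\fa$, and let the $E_i$ be the components of $D$. Then $b-\sum b(E_i)E_i=(1-t)A_{Y,D}+ta_1\ge0$. This proves (1), and (2) follows by taking $\fa=I_\Sigma$.

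For (3), let $s\le1$ be maximal such that $b_s=(1-s)A_{W,W_0}+sb\ge0$ near $W_0$. It exists by (1). If $s<1$, then by (1) there is an lc place $E\ne W_0$ of $b_s$ whose centre meets $W_0$. Let $W'\to W$ extract $E$, if it is exceptional. By Corollary \ref{c_local}(1), $0\le b_s\le A_{W',W_0'+E}$. The divisors $E$ and $W_0'$ meet along a divisor $\Gamma$ over $W_0$, which has coefficient one in the different. So $b_s(E_m)=0$ for the divisors $E_m$ of Lemma \ref{l_adj}. That is,
\[
(1-s)A_{W_0}(\Gamma)+s(a_0-c\fa|_{W_0})(\Gamma)=0.
\]
This is impossible, because $W_0$ is klt.
\end{proof}

\section{The MMP for foliations}\label{s_mmp}

From now on, $\omega$ defines a foliation $\F$ of rank $r$. We first show that the MMP can be run.

\begin{proposition}\label{p_run}
Let $X$ be projective, $\Q$-factorial and klt, let $(\F,\Delta)$ be log canonical, and put $L=K_\F+\Delta$. Let $H$ be ample.

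Then we may run an $L$-MMP $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ with scaling of $H$. Each $X_i$ is $\Q$-factorial and klt, and is of Fano type over the base of its extremal contraction. If the MMP is infinite, then its nef thresholds $\lambda_i$ tend to zero.
\end{proposition}

\begin{proof}
Let $\lambda>0$ be such that $L+\lambda H$ is pseudo-effective. Choose $t<1$ such that $H_1=\lambda H+(1-t)(L-K_X)$ is ample, and put $m=1/(1-t)$. Choose $\delta\in(0,\lambda)$ such that $H_1-(2m+1)\delta H$ is ample.

Taking small members of $H_1$ and $\delta H$, we get a $t$-pair with boundary $t\Delta+H_1+\delta H$. Its divisor is numerically equivalent to $L+(\lambda+\delta)H$, and $a\ge\frac{1-t}2A_X$. Choose an effective $G$ in this class which exceeds $\sigma(L+(\lambda+\delta)H)$ by at most a small multiple of $A_X$. Apply Theorem \ref{t_comp} with the ample divisor $\delta H$. In the resulting boundary, replace $H_1$ by a small member of $H_1-(2m+1)\delta H$. We obtain a big divisor $\Gamma\ge0$ and $\gamma>0$ such that
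\[
K_X+\Gamma\equiv m(L+(\lambda-\delta)H),\qquad A_{X,\Gamma}+m\,\sigma(L+(\lambda+\delta)H)\ge\gamma A_X .
\]

Suppose that $X_i$ has been constructed and that $|\lambda_i-\lambda|<\delta$. Let $C$ be a small member of $m(\lambda_i-\lambda+\delta)H$. The difference between the pull-backs of $L+\lambda_iH$ and of its nef transform on $X_i$ is at least $\sigma(L+(\lambda+\delta)H)$. So $(X_i,\Gamma_i+C_i)$ is klt.

Hence, while the thresholds stay above $\lambda-\delta$, the steps of the $L$-MMP with scaling are those of the $(K_{X_i}+\Gamma_i)$-MMP with scaling of $C_i$. By \cite[Corollary 1.4.2]{BCHM}, they exist and are finite in number. Taking $\lambda=\lambda_i$ gives the next step. Taking $\lambda=\lim\lambda_i$ shows that this limit cannot be positive.
\end{proof}

\subsection{Good models}
A {\bf good model} is a $\Q$-factorial dlt pair $(Y,D+\Delta)$ such that $D=\lfloor D+\Delta\rfloor$, the divisor $\Delta$ is rational with no invariant component, and $(\F,D^{\rm ninv}+\Delta)$ is log canonical. We put
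\[
L=K_\F+D^{\rm ninv}+\Delta,\qquad M=L-(K_Y+D+\Delta)=N-D^{\rm inv}.
\]
We write $a$ for the log discrepancy of $L$, and $A=A_{Y,D+\Delta}$. Unless stated otherwise, lc centres are those of $a$.

The divisor $L_t=K_Y+D+\Delta+tM$ defines a $t$-pair, with $a_t=(1-t)A+ta$. Corollary \ref{c_local}(1) gives $a_t\le A$, that is,
\begin{equation}\label{e_aA}
a\le A .
\end{equation}
This uses only that $Y$ is $\Q$-factorial klt and that $a_t\ge0$ for some $t\in(0,1)$.

A {\bf step} $Y\dashrightarrow Y^+$ is the divisorial contraction or the flip of an $L$-negative extremal birational contraction $f\colon Y\to Z$, with $Y$ of Fano type over $Z$. For $t$ near $1$ it is also $L_t$-negative. So it does not decrease $a$ or $a_t$, and it strictly increases both on divisors centred in $\Exc f$. Thus the lc centres on $Y^+$ are the transforms of the lc centres on $Y$ which are not contained in $\Exc f$. By \eqref{e_aA}, $Y^+$ is again a good model.

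\begin{lemma}\label{l_lift}
Let $Y\dashrightarrow Y^+$ be a step. Let $Y'\to Y$ be a projective birational morphism of good models which is crepant for $L$ and of Fano type. Then a finite sequence of steps over $Z$ leads from $Y'$ to a good model with the same properties over $Y^+$.
\end{lemma}

\begin{proof}
Choose a klt pair $(Y',\Theta)$ with $-(K_{Y'}+\Theta)$ ample over $Y$. For $t$ near $1$, the divisor $H=-tL-(1-t)(K_{Y'}+\Theta)$ is ample over $Z$. Add a small member of $H$ to the $t$-pair $tL+(1-t)(K_{Y'}+\Theta)$. The result is numerically trivial over $Z$, and its log discrepancy is at least $\gamma A_{Y'}$ for some $\gamma>0$.

Theorem \ref{t_comp} gives a klt boundary $\Gamma\ge H$ with $K_{Y'}+\Gamma\equiv_ZH/2$. The boundary $\Gamma-H$ shows that $Y'$ is of Fano type over $Z$. So an $L$-MMP over $Z$ ends with a model on which $L$ is semi-ample over $Z$. Its ample model is $Y^+$.
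\end{proof}

A {\bf stratum} is an irreducible component $S$ of an intersection of $p\ge0$ components of $D$. For $p=0$ this means $S=Y$. Let $x_1,\dots,x_p$ be local equations of these components.

By \eqref{e_aA}, we have $a=A=0$ on the monomial valuations at $S$. So by (L3), $\F$ defines a subbundle of $T_Y(-\log D)$ at the generic point of $S$. Let $\varrho$ be the rank of its image in $T_S$.

Call a point of $S$ \emph{regular} if the following hold near it. The variety $Y$ is smooth, $D+\Delta$ is the simple normal crossing divisor $x_1\cdots x_p=0$, and some form
\[
\omega\wedge dy_1\wedge\dots\wedge dy_\varrho\wedge\dlog x_I
\]
generates $K_Y+D+M$. The points which are not regular form a closed subset $\Sigma_S\subsetneq S$, which contains all the smaller strata in $S$.

The next result is the only place where we use that $\F$ is closed under the Lie bracket.

\begin{proposition}\label{p_flat}
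Let $f\colon Y\to Z$ be the contraction of a step, and let $S$ be a stratum which meets $\Exc f$. If $\Sigma_S$ contains no lc centre, then $M\equiv_Z0$.
\end{proposition}

\begin{proof}
Suppose instead that $\pm M$ is ample over $Z$, for one choice of sign. Replace $Z$ by a small affine neighbourhood of a point of $f(S\cap\Exc f)$.

\medskip

\emph{Step 1: a cover on which $M$ is trivial.}
The algebra $\bigoplus_{k\in\mathbb Z}H^0(Y,\pm kM)u^k$ is finitely generated. Its spectrum $\widehat Y$ has a $\Gm$-action, generated by $\xi=u\partial_u$. The Seifert bundle of $\pm M$ over $Y$ is an open subset of $\widehat Y$ whose complement has codimension at least two. A hat denotes the closure of a pull-back. Over the chosen point of $Z$ there is a fixed point $o$. It is the only closed orbit in its fibre, so $o\in\widehat S$.

Let $v$ be a $\Gm$-invariant divisorial valuation over $\widehat Y$, with restriction $v_0$ to $Y$. As $\pm M$ is ample, $s:=v(u)\mp M(v_0)\ge0$. If $G\equiv_Z\pm\lambda M$, then $\widehat G$ is $\R$-Cartier and
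\begin{equation}\label{e_hat}
\widehat G(v)=G(v_0)+\lambda s.
\end{equation}
Hence $\widehat Y$ is $\Q$-factorial. It is also klt, as we see from a klt pair on $Y$ which is numerically trivial over $Z$.

The form $\widehat\omega=u^{\pm1}\omega$ is logarithmic along $\widehat D$ and has no zeros in codimension one. It defines the pulled back foliation $\widehat\F$. By \eqref{e_hat},
\[
\widehat a_t(v):=A_{\widehat Y,\widehat D+\widehat\Delta}(v)-t\,\ell_v(\widehat\omega)=a_t(v_0)+\lambda_ts,
\]
where $L_t\equiv_Z\mp\lambda_tM$ and $\lambda_1>0$. By Corollary \ref{c_res}(2), there is $\gamma>0$ such that, for all $t$ near $1$,
\begin{equation}\label{e_lower}
\widehat a_t(v)\ge\gamma\big(I_{\Sigma_S}(v_0)+s\big).
\end{equation}

\medskip

\emph{Step 2: a foliation with smaller leaves.}
Put $\Omega=d\widehat\omega$. Since $\iota_\xi\Omega=\pm\widehat\omega$, property (L1) gives $\ell_v(\Omega)=\ell_v(\widehat\omega)$ for all $\Gm$-invariant $v$. The form $\Omega$ is closed and decomposable. So it defines a foliation $\mathcal G$ of rank $r$, which is the lift of $\F$ by the Bott connection. Near a general point of $\widehat S$ we have $\widehat\F=\mathcal G\oplus\OO\xi$, as subbundles of $T(-\log\widehat D)$.

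We claim that the image of $\mathcal G$ in $T_{\widehat S}$ has rank $\varrho$. Let $\partial$ be a local section of $\widehat\F$ which induces the zero vector field on $\widehat S$. The Lie derivative $\mathcal L_\partial$ acts linearly on $\Omega^1(\log\widehat D)|_{\widehat S}$. It kills $\Omega^1_{\widehat S}$ and maps each $\dlog x_i$ into $\Omega^1_{\widehat S}$, so it is nilpotent. As $\iota_\partial\Omega=\mathcal L_\partial\widehat\omega$ is a multiple of $\widehat\omega$, it vanishes along $\widehat S$. Thus the kernel of $\widehat\F\to T_{\widehat S}$ lies in $\mathcal G$. The image of $\widehat\F$ has rank $\varrho+1$, and the claim follows.

\medskip

\emph{Step 3: degeneration of the leaves.}
Fix $k\gg0$. For general $y\in\widehat S$, let $\Lambda\subset\widehat S$ be the $\varrho$-dimensional formal leaf of $\mathcal G$ through $y$. Put $\fa_y=I_\Lambda+\mathfrak m_y^k$. These ideals have colength at most $k^\varrho$, and they form a $\Gm$-stable algebraic family.

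In the closure of this family in the Hilbert scheme, the fibre over $o$ is projective, so it has a fixed point $\fa_0$. This is a $\Gm$-invariant ideal which is cosupported at $o$ and contains $I_{\widehat S}$. Choose a smooth curve $C$, with a parameter $z$, and a flat family $\fa$ on $W=\widehat Y\times C$ whose fibre over $z=0$ is $\fa_0$ and whose other fibres are of the form $\fa_y$. For $t<1$ near $1$, consider the $t$-pair on $W$ with log discrepancy
\[
a_W=A_{W,\widehat D+\widehat\Delta+W_0}-t\,\ell(\Omega\wedge\dlog z).
\]

At a point of the cosupport of $\fa$ outside $W_0$, choose coordinates which include the $x_i$, such that $\Lambda$ is a coordinate subspace modulo $\mathfrak m^k$. Give weight $1$ to the $\varrho$ coordinates along $\Lambda$ and weight $k$ to the others, and let $v'$ be the resulting monomial valuation. Then $\fa(v')\ge k$.

Up to a unit, $\Omega\wedge dz$ is the contraction of a logarithmic volume form with $r$ generators of $\mathcal G$. Each generator is tangent to $\Lambda$, so it lowers weights by at most one. Hence $a_W(v')\le r+(1-t)(n+2)k$. Choose $t$ so that this is at most $r+1$. Then $a_W-\frac{r+2}k\fa$ takes negative values over every neighbourhood of $W_0$.

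By Corollary \ref{c_res}(3), the restriction of this function to $W_0=\widehat Y$ takes a negative value. By Corollary \ref{c_local}(3), it does so at a $\Gm$-invariant valuation $v$. By Step 2, this means that
\begin{equation}\label{e_upper}
\widehat a_t(v)<\frac{r+2}k\,\fa_0(v).
\end{equation}
In particular, $v$ is centred at $o$.

\medskip

\emph{Step 4: counting functions.}
From now on, constants are independent of $k$. Fix homogeneous generators of $\mathfrak m_o$, and let $x_i$ now denote homogeneous equations of multiples of the $p$ components of $\widehat D$ through $\widehat S$. For generators $y_0,\dots,y_\varrho$, put $dy=dy_0\wedge\dots\wedge dy_\varrho$. If $\widehat\omega\wedge dy\wedge\dlog x_I$ is a non-zero form of top degree, it is a section of $K_{\widehat Y}+\widehat D$. Let $J$ be the sum of its divisor and of $\widehat\Delta$. By (L1) and \eqref{e_aA},
\[
\ell_v(dy)\le\widehat a_1(v)+J(v)\le C\,\widehat a_t(v)+J(v).
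\]

Over $Y$, the intersection of $\widehat S$ with these finitely many divisors $J$ lies above $\Sigma_S$. So the Nullstellensatz, \eqref{e_hat} and \eqref{e_lower} give
\[
\min\big\{I_{\widehat S}(v),\ \min_JJ(v)\big\}\le C\,\widehat a_t(v).
\]
We have $I_{\widehat S}(v)\ge\fa_0(v)$. So by \eqref{e_upper}, for large $k$ this minimum is attained by some $J$. For the corresponding $y_i$ we get $\ell_v(dy)\le C\fa_0(v)/k$.

By (L2), $\ell_v(dy)$ is the log discrepancy of the restriction of $v$ to the affine space with coordinates $y_i$. A non-zero polynomial $P$ has log canonical threshold at least $1/\deg P$, so $v(P(y))\le\ell_v(dy)\deg P$. Thus $\fa_0$ contains no non-zero polynomial in $y_0,\dots,y_\varrho$ of degree less than $k/C$. Its colength is therefore at least $(k/C)^{\varrho+1}/(\varrho+1)!$. For large $k$ this exceeds $k^\varrho$, a contradiction.
\end{proof}

\subsection{Termination}
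Suppose that the MMP of Proposition \ref{p_run} is infinite. We call an infinite sequence of steps of good models $Y_0\dashrightarrow Y_1\dashrightarrow\cdots$ {\bf admissible} if there are indices $i_0$ and $0=j_0<j_1<\cdots$ such that the maps $Y_{j_k}\to X_{i_0+k}$ are morphisms, not necessarily proper, which are crepant for $L$.

Three operations preserve admissibility. We may truncate at some $j_k$. We may delete a closed subset whose transforms meet no exceptional locus. Finally, we may lift the sequence by Lemma \ref{l_lift}.

Let $V\subset Y_0$ be a subvariety with transforms $V_j$. We call $V$ {\bf harmless} if either some $V_j$ is contained in the exceptional locus of the $j$-th step, or $V_j$ is disjoint from that locus for all $j\gg0$.

\begin{lemma}\label{l_stratum}
Let $S$ be a stratum of the first model of an admissible sequence. If $\Sigma_S$ contains no lc centre, then $S$ is harmless.
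\end{lemma}

\begin{proof}
We may assume that no $S_j$ is contained in an exceptional locus. Then no $\Sigma_{S_j}$ contains an lc centre, and adjunction gives klt pairs $(S_j,\Theta_j)$.

Let $e_j$ be the restriction to $S$ of the difference between the pull-backs of $L$ from $Y_0$ and from $Y_j$. These are functions on the divisors over $S$, and they do not decrease with $j$. The difference between two consecutive pull-backs is supported on the full preimage of the exceptional locus. So it suffices to show that $e_j$ is eventually constant.

By Proposition \ref{p_flat}, every step which meets $S_j$ is trivial for $M$. Hence
\begin{equation}\label{e_disc}
A_{S_j,\Theta_j}=A_{S_0,\Theta_0}+e_j\ge\gamma A_W,
\end{equation}
where $\gamma>0$, and $W$ is a fixed smooth projective model of $S$ which resolves $S_0$ and maps to $X_{i_0}$. The coefficients of $\Theta_j$ have the form $1-(1-\phi)/e$, with $\phi$ a sum of coefficients of $\Delta$. By \eqref{e_disc}, $e$ is bounded. So there is an integer $d$ such that all $d\Theta_j$ are integral and $d(K_{S_0}+\Theta_0)$ is Cartier. If $\dim S\le1$, we are done. The rest of the proof is the argument of \cite[\S3]{OAI} and \cite{HW}.

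\medskip

\emph{Step 1: uniform approximation.}
Renumber so that $i_0=0$. Let $\delta_i$ be the restriction to $S$ of the drop of $L$ under $X_i\dashrightarrow X_{i+1}$, and put $\sigma_k=\sum_{i<k}(1-\lambda_k/\lambda_i)\delta_i$. The $\sigma_k$ increase with $k$. As $\lambda_k\to0$, we have $\sigma_k\le e_{j_k}\le\sup_i\sigma_i$. On a model over $W$, the divisor $(L+\lambda_kH)|_W-\sigma_k$ is nef.

Fix $m$. By Nadel vanishing, the decreasing ideals $\J(m\sigma_k)$ on $W$ become globally generated after a twist which does not depend on $k$. So they stabilise to an ideal $\J_m$. Since $-\sigma_k$ is nef over $W$, the function $\sigma_k$ is a pointwise infimum of effective divisors on $W$, and \eqref{e_mult} applies to it. Thus, for $j\gg0$ depending on $m$,
\begin{equation}\label{e_squeeze}
\J_m\le m\,e_j\le\J_m+A_W .
\end{equation}

\medskip

\emph{Step 2: countably many limits.}
We claim that only countably many numbers are limits of subsequences of $e_j(v_j)$, where the $v_j$ are integer valued divisorial valuations with $A_W(v_j)$ bounded.

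Fix a tower of log resolutions $W_m\to W$ of the ideals $\J_1\cdots\J_m$. After passing to a diagonal subsequence, each $K_{W_m/W}(v_j)$ is eventually constant in $j$. These constants are bounded and do not decrease with $m$, so they are equal for $m\ge m_0$. Thus, for fixed $m\ge m_0$ and large $j$, the map $W_m\to W_{m_0}$ is an isomorphism at the centre of $v_j$. It follows that
\[
\J_m(v_j)=\sum_Q\J_m(Q)\,Q(v_j),
\]
where $Q$ runs over the countably many prime divisors of $W_{m_0}$ along which one of the ideals vanishes. We may assume that each $Q(v_j)$ is eventually constant. At most $\dim W$ of these constants are non-zero. They and $m_0$ determine the limit, by \eqref{e_squeeze}. This proves the claim.

\medskip

\emph{Step 3: the Cartier indices of $d(K_{S_j}+\Theta_j)$ are bounded.}
By the base point free theorem, we may check this on small $\Q$-factorialisations. Suppose that the indices tend to infinity at a sequence of points. Take the abelian quasi-\'etale covers $(V_j,o_j)$ given by the subgroups of the local class groups generated by $K_{S_j}$ and $d(K_{S_j}+\Theta_j)$. They are Gorenstein and klt. On $V_j$, the pull-back of $d(K_{S_j}+\Theta_j)$ is the divisor of a semi-invariant function $h_j$, and the order of its character tends to infinity.

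Given $\alpha\in\R/\mathbb Z$, choose $g_j$ acting on $h_j$ with angle $\alpha_j\to\alpha$. Apply Theorem \ref{t_phase} to the groups generated by the $g_j$. The resulting valuations $v_j$ are integer valued on $\mathbb C(S)$. By \eqref{e_disc}, $A_W(v_j)$ and $e_j(v_j)$ are bounded, and $d\,e_j(v_j)\equiv-l\alpha_j\pmod{\mathbb Z}$. By Step 2, a non-zero multiple of $\alpha$ lies in a fixed countable set. This cannot hold for every $\alpha$.

\medskip

\emph{Step 4: conclusion.}
Suppose that $e_{j+1}\ne e_j$. Then $K_{S_{j+1}}+\Theta_{j+1}$ is ample over the base of the step. By Step 3 and relative effective base point freeness \cite{Fuj09}, there is an integer $R$, independent of $j$, such that $R(K_{S_{j+1}}+\Theta_{j+1})$ is relatively free and $R(K_{S_j}+\Theta_j)$ is Cartier.

The relative base ideal $\fb$ of the latter divisor then satisfies $\fb=R(e_{j+1}-e_j)$. It is non-trivial, so its log canonical threshold is at most $n$. Hence, by \eqref{e_disc} and \eqref{e_squeeze}, some divisor $\Gamma$ satisfies
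\[
\gamma A_W(\Gamma)\le A_{S_j,\Theta_j}(\Gamma)\le n\,\fb(\Gamma)\le\frac{nR}mA_W(\Gamma).
\]
This fails for $m>nR/\gamma$ and $j\gg0$.
\end{proof}

\begin{proposition}\label{p_harmless}
Let $S$ be a stratum of the first model of an admissible sequence. Let $V$ be either $S$ or an lc centre contained in $\Sigma_S$. Then $V$ is harmless.
\end{proposition}

\begin{proof}
We argue for all admissible sequences at once, by lexicographic induction on $(\dim S,\dim V)$. We may assume that no $V_j$ is contained in an exceptional locus. Given finitely many harmless proper subvarieties of $V$, we can truncate the sequence and delete their surviving transforms. After this, no lc centre which was contained in one of them remains.

Suppose that $V=S$. By Corollary \ref{c_res}(2) and induction, we can remove in this way all the lc centres in $\Sigma_S$. Then Lemma \ref{l_stratum} applies.

Suppose now that $V\ne S$. Take divisors $E_i$ as in Corollary \ref{c_res}(1) for the ideal $I_V$, including an lc place with centre $V$. Among those $E_i$ which are lc places with centre $V$, let $E$ minimise $A/I_V$, and let $c$ be the minimum. If $c=0$, then $V$ is a smaller stratum, and we conclude by induction. Otherwise $E$ is exceptional. Put
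\[
b_t=ta+(1-t)(A-cI_V).
\]
For $t$ near $1$, we have $b_t(E_i)<0$ only if $E_i$ is an lc place whose centre is strictly contained in $V$. So every lc place with $A<cI_V$ is centred in one of finitely many lc centres, which are harmless by induction. We remove them. By Corollary \ref{c_res}(1) on the new model $Y_0$, we now have $b_t\ge0$ for $t$ near $1$, and $b_t(E)=0$.

Let $Y'\to Y_0$ extract $E$. By Corollary \ref{c_local}(1), $0\le b_t\le A':=A_{Y',D+E+\Delta}$. By \eqref{e_aA} on $Y'$, we also have $a\le A'$. Let $Y''$ be a $\Q$-factorial dlt modification of $(Y',D+E+\Delta)$. Every exceptional divisor of $Y''\to Y_0$ satisfies $a=b_t=0$. So $Y''$ is a good model, crepant for $L$, and of Fano type over $Y_0$. We lift the sequence to $Y''$.

The preimage of $V$ in $Y''$ is a union of components of the reduced boundary. Intersecting it with the strict transform of $S$, we find a stratum $S''$ which maps onto $V$ and has $\dim S''<\dim S$. By induction, $S''$ is harmless. It is never contained in an exceptional locus, because the lifted steps are isomorphisms over the generic point of $V$. So eventually they are isomorphisms near $S''$.

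A step whose exceptional locus meets $V_j$ at a point increases $a$ on all divisors centred over that point. Its lift is therefore not an isomorphism near $S''$. Thus $V$ is harmless.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_main}]
(a) Apply Theorem \ref{t_res} to a log resolution of $(X,\Delta)$, with $D_0$ the reduced sum of the exceptional divisors and of the strict transform of $\Delta$. Since $\Delta_Y\le D^{\rm ninv}$, the pair $(\F_Y,\Delta_Y)$ is log canonical.

(b) The MMP exists by Proposition \ref{p_run}, and it preserves log canonicity by the negativity lemma. Suppose that it is infinite. Since $w\ge0$, we have $A_{Y,\Delta_Y}\ge a\ge0$. So a $\Q$-factorial dlt modification of $(Y,\Delta_Y)$ is a good model which is crepant for $L$. It is of Fano type over $Y$, because $Y$ is $\Q$-factorial and klt. Lemma \ref{l_lift} gives an admissible sequence.

By Proposition \ref{p_harmless}, the stratum $Y_0$ of this sequence is harmless. This is absurd, since each exceptional locus is a non-empty proper subset. So the MMP terminates, either with a nef divisor or with a Mori fibre space.
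\end{proof}

\section{Some open problems}

Theorem \ref{t_main} falls short of two stronger statements, which we have not proved. The first asks for better singularities in part (a). Quotient singularities cannot be avoided, already for rank one foliations on threefolds \cite{McP}.

\begin{conjecture}
Every foliation on a projective variety is birational to a foliation with canonical singularities on a projective variety with quotient singularities.
\end{conjecture}

The second removes the scaling from part (b). For $\F=T_X$ it contains termination of klt flips. In our proof of termination, the scaling is what gives \eqref{e_squeeze}.

\begin{conjecture}
Let $(\F,\Delta)$ be a log canonical foliated pair on a $\Q$-factorial klt projective variety. Then every sequence of $(K_\F+\Delta)$-flips is finite.
\end{conjecture}

\end{document}
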